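# On Multifractality for Critical Power-Law Random Band Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a particle on $\mathbb Z$ in a random potential, with Gaussian hopping amplitudes of size $b/|x-y|$. This is the borderline decay rate for Anderson localization, and the eigenvectors have been predicted to be multifractal. We prove this for small $b$, when the potential has a Cauchy component. The inverse participation ratio decays as a power of the volume, with an exponent equal to $b$ up to a logarithmic factor, and the infinite-volume spectral measure is singular continuous. The proof is multiscale, and adapts a resonance-counting device that Imbrie used for many-body localization to a setting in which resonances occur at the same rate on every scale.

## 1 Introduction

### 1.1 Background

How slowly can hopping decay before localization fails? Anderson's argument [5] requires decay faster than $r^{-d}$ in dimension $d$, and under this condition Aizenman and Molchanov [2] proved localization at strong disorder. For hopping of size $b\,r^{-d}$, a site has a resonant partner at distance between $R$ and $2R$ with probability of order $b$, for every $R$. Levitov [14] argued that the eigenvectors are then neither localized nor extended, however small $b$ is.

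The one-dimensional version is the critical power-law random band matrix of [18]. It is a standard model of the Anderson transition [8]. Its eigenvectors are expected to be multifractal:
$$\sum_x|\psi(x)|^{2q}\approx L^{-(q-1)D_q}$$
in volume $L$, with dimensions $D_q$ that lie strictly between $0$ and $1$ and vary with $q$. Mirlin and Evers [17] used Levitov's renormalization group to predict $D_q\approx \mathrm{const}\cdot b\,\Gamma(q-\frac12)/\Gamma(q)$ for $q>\frac12$ and small $b$.

There are rigorous results on several related models:

- Fractal eigenvectors occur in the mean-field Rosenzweig–Porter model [6, 21].
- The hierarchical analogue [9] of the band matrix has been analyzed away from its critical point [20].
- Resonances produce extended states on trees [4].
- Multifractality has been proved for a singular billiard [13].
- Band matrices are delocalized when the band grows fast enough with the volume [22].

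To our knowledge, the critical model at fixed $b$ has remained open. In particular, we know of no earlier proof that $D_2>0$, or that $D_2<1$.

We study the following model. Let $\Lambda\subset\mathbb Z$ be an interval of $L$ sites. Let $H$ be a real symmetric matrix on $\ell^2(\Lambda)$ with independent entries up to symmetry. The off-diagonal entries are centered Gaussians with
$$\frac{b^2}{4(x-y)^2}\le \mathbb E H_{xy}^2\le\frac{b^2}{(x-y)^2}.\tag{1.1}$$
For $b\le 1$ this includes the usual profile $b^2/(b^2+(x-y)^2)$. The diagonal entries are
$$H_{xx}=V_x=U_x+\zeta_x .\tag{1.2}$$
Here the $\zeta_x$ are standard Cauchy variables, the $U_x$ are identically distributed with an arbitrary law, and all are independent. The density $\rho$ of $V_x$ is continuous, positive and at most $1/\pi$.

The choice $U=0$ gives Lloyd's potential [15]. After rescaling, (1.2) also covers a Gaussian potential plus an arbitrarily small Cauchy part.

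### 1.2 Results

Fix a bounded energy interval $J$ of positive length. Let $(E_\alpha,\psi_\alpha)$ be the normalized eigenpairs of $H$, and put
$$I_q(L)=\frac1L\,\mathbb E\sum_{\alpha:\,E_\alpha\in J}\ \sum_{x\in\Lambda}|\psi_\alpha(x)|^{2q}.$$
Constants $c,C$ depend only on $J$ and the law of $U_0$. Constants $C_1$ may also depend on $b$ and $q$.

**Theorem 1.1.** *There are $b_0,c,C>0$ such that the following holds for $0<b<b_0$ and all large $L$, with*
$$D_-=\frac{c\,b}{\log(1/b)},\qquad D_+=C\,b\log(1/b).$$
*For $1<q\le2$,*
$$C_1^{-1}L^{-(q-1)D_+}\le I_q(L)\le C_1L^{-(q-1)D_-}.\tag{1.3}$$
*For $\frac23\le q<1$,*
$$C_1^{-1}L^{(1-q)D_-}\le I_q(L)\le C_1L^{(1-q)D_+}.\tag{1.4}$$
*For every $q>0$,*
$$I_q(L)\ge C_1^{-1}L^{1-16q}.\tag{1.5}$$

Thus for $q\in[\frac23,2]\setminus\{1\}$, every limit point of $\log I_q/((1-q)\log L)$ lies in $[D_-,D_+]$. As $q\downarrow0$, the limit points tend to $1$. The dimensions are therefore nontrivial and not constant in $q$. Up to a logarithm, they have the predicted size.

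**Theorem 1.2.** *Let $b<b_0$, and let $\mu_k$ be the spectral measure of $\delta_0$ for $\Lambda=(-2^k,2^k)\cap\mathbb Z$. Almost surely $\mu_k$ converges weakly to a probability measure $\mu$, which is purely singular continuous in the interior of $J$. Its Stieltjes transform $F$ satisfies*
$$\mathbb E\ \eta\int_J(\operatorname{Im}F(E+i\eta))^2\,dE\le C_1\eta^{D_-},\qquad 0<\eta\le1.\tag{1.6}$$

We do not obtain the constant in the formula of [17], or the existence of the limit defining $D_q$. The proof uses $d=1$, small $b$, and the Cauchy component in (1.2). A purely Gaussian diagonal is not covered.

### 1.3 Methods

Three elements of our argument have counterparts in Imbrie's proof of many-body localization [11]; see also [7, 12]. The third, and the use of Markov's inequality in the second, come from there.

1. The system is solved on a geometric sequence of length scales. A state of a solved block serves as a single degree of freedom, which is rotated by its couplings to the next scale.
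2. Long-range terms are controlled by fractional moments of chains of energy denominators, each integrated over its own random variables. Markov's inequality turns these moments into probabilities of resonances.
3. Overlapping resonances are thinned to a disjoint family by keeping every other one.

In [11] the resonance probabilities are summable over scales. Here they are not, and their accumulated effect is what we want to measure. We therefore follow one column of the diagonalizing rotation, at fixed energy, and show that its unnormalized length grows by a definite amount per scale. Our analogue of the percolation argument of [11] takes place on the axis of scales instead of in space. It shows that later scales rarely undo the growth achieved on earlier ones.

Cutting a block out of the chain severs short bonds, which are not small compared with the level spacing of the block. So we must show that the block state has little weight near the cut. This is done by a fractional moment expansion in the spirit of [2], over intervals of all sizes instead of single sites.

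The Cauchy component gives a resolvent bound in terms of the $\ell^2$ norm of a source, even when the source and the resolvent depend on the same hopping amplitudes. A related bound for continuum operators appears in [1]. The separation of one Gaussian direction in Section 4.3 resembles a device in [3].

## 2 First Step

This section describes the effect of adding one set of sites to a block. It also relates the resulting vectors to $I_q$.

We translate $\Lambda$ so that the site under study is the origin. It need not be the center of $\Lambda$, and all bounds are uniform in its position. We write $\chi_S$ for the projection onto $S$, and $f\cdot g=\sum_x f(x)g(x)$ for the bilinear product.

### 2.1 Block States

Let $0\in A\subset\Lambda$ and $z=E+i\eta$ with $\eta>0$. Let $G_A(z)$ be the inverse of the restriction of $H-z$ to $A\setminus\{0\}$, extended by zero. Put $h=(H_{x0})_{x\ne0}$ and
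$$u_A(z)=\delta_0-G_A(z)h.\tag{2.1}$$
This is the unique vector supported in $A$ that has $u(0)=1$ and solves $(H-z)u=0$ on $A\setminus\{0\}$. It does not depend on $V_0$.

For $0<\eta'<\eta$, the spectral theorem gives
$$\begin{aligned}\|u_A(E+i\eta')-u_A(E+i\eta)\|^2&\le\|u_A(E+i\eta')\|^2-\|u_A(E+i\eta)\|^2,\\ \|u_A(E+i\eta/2)\|&\le2\|u_A(E+i\eta)\|.\end{aligned}\tag{2.2}$$
The first bound follows from $(\eta-\eta')^2\le\eta^2-\eta'^2$. In particular, $\|u_A\|$ increases as $\eta$ decreases.

If $A\subset A'$, uniqueness gives
$$u_{A'}=u_A-G_{A'}f,\qquad f=\chi_{A'\setminus A}Hu_A.\tag{2.3}$$
Let $\mathcal F(A)$ be generated by the random variables all of whose indices lie in $A$. The couplings from $A$ to its complement are independent of $\mathcal F(A)$, so
$$\mathbb E\big[\|f\|^2\,\big|\,\mathcal F(A)\big]\le b^2\sum_{x\in A}\sum_{y\in A'\setminus A}\frac{|u_A(x)|^2}{(x-y)^2}.\tag{2.4}$$

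### 2.2 Averaging over the Diagonal

If $B$ is self-adjoint and $\Gamma>0$, then
$$\operatorname{Im}\langle f,(B-i\Gamma)^{-1}f\rangle\ge0,\qquad|\langle f,(B-i\Gamma)^{-1}f\rangle|\le\|\Gamma^{-1/2}f\|^2.\tag{2.5}$$
For the second bound, note that $(\Gamma^{-1/2}B\Gamma^{-1/2}-i)^{-1}$ has norm at most one.

**Lemma 2.1.** *Let $B$ be a fixed real symmetric matrix, let $S$ be a set of its indices, and put $G=(B+\sum_{x\in S}\zeta_x\chi_{\{x\}}-z)^{-1}$. Then*
$$\mathbb EG=(B-z-i\chi_S)^{-1},\qquad\mathbb E(\operatorname{tr}\chi_SG)^2=(\mathbb E\operatorname{tr}\chi_SG)^2.\tag{2.6}$$
*For fixed vectors $f,g$ supported in $S$ and $0<s<1$,*
$$\mathbb E|\langle g,Gf\rangle|^s\le\frac{C\|f\|^s\|g\|^s}{1-s},\qquad\mathbb E\|\chi_SGf\|^s\le\frac{C|S|^{s/2}\|f\|^s}{1-s}.\tag{2.7}$$

*Proof.* The resolvent is bounded and holomorphic in each $\zeta_x$ in the lower half-plane. The Cauchy density is the Poisson kernel at $-i$. So any bounded holomorphic function of these variables is averaged by setting $\zeta_x=-i$, as in [15]. This gives (2.6).

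For $f\neq0$, the function $\Phi=\langle f,Gf\rangle$ takes values in the upper half-plane. Hence $\Phi^s$ is holomorphic and
$$\cos(\pi s/2)\,|\Phi|^s\le\operatorname{Re}(e^{-i\pi s/2}\Phi^s).$$
Averaging and using (2.5), we get $\mathbb E|\Phi|^s\le\|f\|^{2s}/\cos(\pi s/2)$. Polarization with unit vectors gives the first bound in (2.7).

For the second, take $g$ to be an independent standard Gaussian vector on $S$. Then use $\mathbb E_g|\langle g,w\rangle|^s\ge c\|\chi_Sw\|^s$ and $\mathbb E\|g\|^s\le|S|^{s/2}$. ∎

We also need Minami's estimate [16]; see [10] for a short proof.

**Lemma 2.2** (Minami). *In the setting of Lemma 2.1, for distinct $x,y\in S$,*
$$\mathbb E\big[\operatorname{Im}G_{xx}\operatorname{Im}G_{yy}-(\operatorname{Im}G_{xy})^2\big]\le1.$$
*If $S$ contains all indices, the probability that an interval of length $\delta$ contains two or more eigenvalues is at most $C(|S|\delta)^2$.*

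### 2.3 Moments of Eigenvectors

Put $M(z)=h\cdot G_\Lambda(z)h$ and $Y(z)=\|u_\Lambda(z)\|^2$. Both extend to real $E$ outside the spectrum of the minor of $H$ on $\Lambda\setminus\{0\}$. The next identity is a form of spectral averaging [19].

**Proposition 2.3.** *For $q>0$,*
$$\mathbb E\sum_{E_\alpha\in J}|\psi_\alpha(0)|^{2q}=\int_J\mathbb E\big[\rho(E+M(E))\,Y(E)^{1-q}\big]\,dE.\tag{2.8}$$
*Moreover, if $b$ is small, then for each $E\in J$ we have $\rho(E+M(E))\ge c$ with probability at least $\frac34$.*

*Proof.* Almost surely the minor has simple spectrum and none of its eigenvectors is orthogonal to $h$. The eigenvalues of $H$ are then the solutions of $V_0=E+M(E)$, with eigenvectors $u_\Lambda(E)/\sqrt{Y(E)}$.

On each component of its domain, $E\mapsto E+M(E)$ increases onto $\mathbb R$ with derivative $Y(E)$. Changing variables from $V_0$ to $E$ gives (2.8).

By (2.7) and Fatou's lemma, $\mathbb E|M(E)|^{1/2}\le C\,\mathbb E\|h\|\le Cb$. This gives the last assertion. ∎

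It therefore suffices to show that $Y(E)$ grows like a small positive power of $L$.

## 3 Fractional Moments

We now iterate (2.3). This yields the upper bound on $Y$, and it controls the weight of a block state near the ends of the block. Define
$$K_j=\Lambda\cap(-2^j,2^j),\qquad\mathcal F_j=\mathcal F(K_j),\qquad d_j(x)=(|x|+1-2^j)_+.$$
In this section $z$ is fixed, and $A$ ranges over sets with $K_j\subset A\subset\Lambda$.

### 3.1 Sums over Intervals

For an interval $I\subset\mathbb Z$, let $t(I)=\min_Id_j$. Call $I$ *admissible* if $|I|\le t(I)$.

**Proposition 3.1.** *There is an absolute constant $C_0$ with the following property. Let $\frac12\le s<1$, and suppose that $\nu=C_0b^s/(1-s)\le\frac1{100}$. Put*
$$\mathfrak a=\max_A\mathbb E\big[\|\chi_{\{d_j<2^j\}}u_A\|^s\,\big|\,\mathcal F_j\big],\qquad\omega(t)=(1+2^{-j}t)^\nu.$$
*Then for every $A$ and every admissible $I$, with $t=t(I)$,*
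$$\mathbb E\big[\|\chi_Iu_A\|^s\,\big|\,\mathcal F_j\big]\le\mathfrak a\,(|I|/t)^{3s/4}\,\omega(t).\tag{3.1}$$

*Proof.* Let $\kappa$ be the least number such that (3.1) holds for all $A$ and $I$ with an extra factor $\kappa$ on the right. It is finite, because $\|u_A\|\le1+\|h\|/\eta$, $\mathfrak a\ge1$, and only finitely many pairs $(A,I)$ matter.

Fix $A$ and $I$. Put $\ell=|I|$, $S=A\cap I$ and $A^\circ=A\setminus I$. By (2.3),
$$\chi_Iu_A=-\chi_SG_Af,\qquad f=\chi_SHu_{A^\circ}.$$
The vector $f$ does not depend on the $\zeta_x$ with $x\in S$. Apply (2.7), then (2.4) and Jensen's inequality. The left side of (3.1) is at most
$$\frac{Cb^s}{1-s}\ \mathbb E\Big[\Big(\sum_x\frac{\ell^2\,|u_{A^\circ}(x)|^2}{\delta_x(\delta_x+\ell)}\Big)^{s/2}\,\Big|\,\mathcal F_j\Big],\qquad\delta_x=\operatorname{dist}(x,I).\tag{3.2}$$
We divide the sites into three classes and use the subadditivity of $r\mapsto r^{s/2}$.

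*Sites near $I$.* For each $n\ge0$ with $2^{n+1}\le t/2$, the sites with $2^n\le\delta_x<2^{n+1}$ form two admissible intervals $I'$ with $t/2\le t(I')\le3t$. Their total contribution to the expectation in (3.2) is at most
$$C\kappa\,\mathfrak a\,\omega(t)\sum_{n}\Big(\frac{\ell^2}{2^n(2^n+\ell)}\Big)^{s/2}\Big(\frac{2^n}t\Big)^{3s/4}\le C\kappa\,\mathfrak a\,\omega(t)(\ell/t)^{3s/4}.$$
The sum is geometric on both sides of $2^n=\ell$, since $\frac12<\frac34<1$. All remaining sites have $\delta_x>t/4$.

*Remaining sites with $d_j(x)<2^j$.* These contribute at most $C\mathfrak a(\ell/t)^s$.

*Remaining sites with $2^n\le d_j(x)<2^{n+1}$, for some $n\ge j$.* For each $n$, these lie in two admissible intervals, and they satisfy $\delta_x\ge\max(t,2^n)/16$. They contribute at most
$$C\kappa\,\mathfrak a\sum_{n\ge j}\Big(\frac\ell{\max(t,2^n)}\Big)^s\omega(2^n)\le C\nu^{-1}\kappa\,\mathfrak a\,\omega(t)(\ell/t)^s.$$

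Altogether,
$$\kappa\le \frac{Cb^s}{1-s}\Big(1+\frac\kappa\nu\Big)=\frac C{C_0}(\nu+\kappa),$$
with $C$ absolute. Taking $C_0=2C$ gives $\kappa\le\nu\le1$. ∎

For $j=0$ we have $\mathfrak a=1$. Summing (3.1) over dyadic intervals gives
$$\mathbb E\|u_A\|^s\le C\nu^{-1}L^\nu\qquad\text{whenever }0\in A\subset\Lambda.\tag{3.3}$$

### 3.2 Boundary Layers

For $u$ supported in $K_i$, define
$$\|u\|_i^2=\sum_x\frac{2^i}{2^i-|x|}\,|u(x)|^2\ \ge\ \|u\|^2.$$
This norm measures how strongly $u$ is coupled to the exterior of $K_i$.

**Lemma 3.2.** *Let $b$ be small. For $K_i\subset A\subset\Lambda$,*
$$\mathbb E\big[\|u_A-u_{K_i}\|^{1/2}\,\big|\,\mathcal F_i\big]\le C\Big(\frac{b^2}{2^i\eta}\Big)^{1/4}\|u_{K_i}\|_i^{1/2}.\tag{3.4}$$
*For $i>j$,*
$$\mathbb E\big[\|u_{K_i}\|_i^{1/2}\,\big|\,\mathcal F_j\big]\le C\,2^{(i-j)/100}\max_{K_j\subset A\subset\Lambda}\mathbb E\big[\|u_A\|^{1/2}\,\big|\,\mathcal F_j\big].\tag{3.5}$$

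*Proof.* With $f$ as in (2.3),
$$\|u_A-u_{K_i}\|^2=\|G_Af\|^2=\eta^{-1}\operatorname{Im}\langle f,G_Af\rangle.$$
Apply (2.7) with $s=\frac14$ and $S=A\setminus K_i$. By (2.4), the conditional mean of $\|f\|^2$ is at most $Cb^22^{-i}\|u_{K_i}\|_i^2$. This proves (3.4).

For $0\le n\le i-3$, the sites with $2^n\le2^i-|x|<2^{n+1}$ form two admissible intervals with $2^{i-2}\le t\le2^i$. Apply Proposition 3.1 with $s=\frac12$. These intervals contribute at most
$$C\,\mathfrak a\,2^{(i-j)/100}\,2^{(i-n)/4}\,2^{-3(i-n)/8}$$
to the left side of (3.5), and this is summable in $n$. On all other sites the weight in $\|\cdot\|_i^2$ is at most $4$. ∎

## 4 The General Step

We turn to the lower bound on $Y$. Section 4.1 attaches an energy resolution to each block. Section 4.2 shows that on most scales the block state is close to the state of the whole system at that resolution. Section 4.3 shows that the block state changes appreciably between scales. By (2.2), each such change increases $Y$.

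### 4.1 Starting Point

Fix $E\in J$. Let $a\ge80$ be the constant chosen in Proposition 4.2 below, and take $b$ small with $ab\le1$. Set
$$m=\lceil64\log_2(1/b)\rceil,\qquad\eta_j=ab\,2^{m-j},\qquad\varepsilon=\frac{b^2}{2^j\eta_j}\le b^{64}.$$
Note that $\varepsilon$ does not depend on $j$. With $z_j=E+i\eta_j$, write
$$u_{ij}=u_{K_i}(z_j),\qquad u_j=u_{jj},\qquad N_j=\|u_j\|_j,\qquad w_j=u_\Lambda(z_j).$$
The vector $u_j$ is $\mathcal F_j$-measurable. The vector $w_j$ is not, but $\|w_j\|$ is nondecreasing in $j$.

By (3.4), for every $A\supset K_j$,
$$\mathbb E\big[\|u_A(z_j)\|^{1/2}\,\big|\,\mathcal F_j\big]\le C(\|u_j\|+\varepsilon^{1/2}N_j)^{1/2}.$$
Combining this with (3.5) and (2.2) gives
$$\mathbb E\big[N_{j+1}^{1/2}\,\big|\,\mathcal F_j\big]\le C(\|u_j\|+\varepsilon^{1/2}N_j)^{1/2}.\tag{4.1}$$
Combining it with (3.4) and (3.5) gives, for $i\ge j$,
$$\mathbb E\big[\|u_{i+1,j}-u_{ij}\|^{1/2}\,\big|\,\mathcal F_j\big]\le C\varepsilon^{1/4}\,2^{-(i-j)(\frac14-\frac1{100})}N_j^{1/2}.\tag{4.2}$$

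### 4.2 Resonant Intervals

Call an interval of scales $[j,i]$ *resonant* if
$$\|u_{i+1,j}-u_{ij}\|>\varepsilon^{1/4}2^{-(i-j)/4}N_j.$$
This event belongs to $\mathcal F_{i+1}$. By (4.2) and Markov's inequality,
$$P\big([j,i]\text{ is resonant}\,\big|\,\mathcal F_j\big)\le C\varepsilon^{1/8}2^{-(i-j)/10}.\tag{4.3}$$

Call the scale $j$ *resonant* if it is the left endpoint of a resonant interval. If it is not, summing over $i$ gives
$$\|w_j-u_j\|\le7\varepsilon^{1/4}N_j.\tag{4.4}$$
Call $j$ *good* if it is not resonant and $N_j<\varepsilon^{-1/8}\|w_j\|$. For good $j$,
$$\|w_j-u_j\|\le7\varepsilon^{1/8}\|w_j\|.\tag{4.5}$$

**Proposition 4.1.** *Let $B_n$ be the number of scales in $[0,n]$ that are not good. Then*
$$\mathbb E\,e^{B_n/240}\le e^{Cb^2(n+1)}.$$

*Proof.* We first bound the number $R_n$ of resonant scales in $[0,n]$. Choose a resonant interval for each of them, and pass to a minimal subfamily with the same union. Order this subfamily from left to right. Its even members are then pairwise disjoint, and so are its odd members. One of these two families covers at least $R_n/2$ scales.

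For disjoint intervals, the bounds (4.3) multiply by successive conditioning. Summing over all disjoint families with left endpoints in $[0,n]$, and using $e^{1/20}<2^{1/10}$, we obtain
$$\mathbb E\,e^{R_n/40}\le\Big(1+C\varepsilon^{1/8}\sum_{r\ge0}e^{(r+1)/20}2^{-r/10}\Big)^{n+1}\le e^{Cb^2(n+1)}.\tag{4.6}$$

Next we control $\beta_j=N_j/\|w_j\|$, which starts at $\beta_0\le1$. Put
$$A_j=\max\Big(1,\frac{N_{j+1}}{\|u_j\|+\varepsilon^{1/2}N_j}\Big).$$
Since $\|u_j\|\le N_j$ and $\|w_{j+1}\|\ge\|w_j\|$, we always have $\beta_{j+1}\le2A_j\beta_j$. If $j$ is not resonant, (4.4) improves this to
$$\beta_{j+1}\le2A_j\max(1,8\varepsilon^{1/4}\beta_j).$$

Let $\lambda=\frac1{16}\log(1/\varepsilon)$, and put
$$y_j=(\log\beta_j-\lambda)_+,\qquad x_j=(\log 2A_j-\lambda)_+.$$
For small $b$ we have $\lambda\ge1$ and $8\varepsilon^{1/4}\le e^{-3\lambda}$. The two bounds on $\beta_{j+1}$ then give
$$y_{j+1}\le y_j-\min(y_j,\lambda)+x_j+2\lambda\,\mathbf 1_{\{j\text{ resonant}\}}.$$
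Sum this over $0\le j\le n$, using $y_0=0$. A nonresonant scale that is not good has $y_j\ge\lambda$. Hence
$$B_n\le3R_n+\sum_{j\le n}x_j.$$

The variable $x_j$ is $\mathcal F_{j+1}$-measurable, and (4.1) gives
$$\mathbb E[e^{x_j/2}\,|\,\mathcal F_j]\le1+Ce^{-\lambda/2}\le1+Cb^2.$$
The proposition follows from this bound, (4.6) and the Cauchy–Schwarz inequality. ∎

### 4.3 Perturbation Step

We now show that the couplings of $u_j$ to a shell at distance about $2^j$ rotate it by an angle whose mean square is at least of order $b$. No assumption on the block is needed. Define
$$X_j=\min\Big(1,\frac{\|u_{j+m}-u_j\|^2}{\|u_j\|^2}\Big).$$

**Proposition 4.2.** *If $a$ is a large enough constant and $b$ is small, then $\mathbb E[X_j\,|\,\mathcal F_j]\ge cb$ whenever $6\cdot2^j\le L$.*

*Proof.* All expectations are conditional on $\mathcal F_j$. Put
$$R=2^j,\qquad A=K_{j+m},\qquad\eta=\eta_{j+m}=ab/R,\qquad\sigma=b/(8R).$$
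One of the two intervals $\pm[2R,3R)$ lies in $\Lambda$; call it $S$. Choose a real unit vector $v$, proportional to the larger of $\operatorname{Re}u_j$ and $\operatorname{Im}u_j$. Then $\alpha=v\cdot u_j/\|u_j\|$ satisfies $\frac12\le|\alpha|^2\le1$.

*Separating one direction.* The entries of $H$ between $S$ and $K_j$ have variance at least $\sigma^2$. We may therefore write this block of $H$ as $\sigma\mathsf W$ plus an independent Gaussian block, where $\mathsf W$ has independent standard Gaussian entries.

The vector $\xi=\mathsf Wv$ is standard Gaussian on $S$ and is independent of $\mathsf W-\xi v^{\mathrm T}$. Thus
$$H=H^\circ+\sigma(\xi v^{\mathrm T}+v\xi^{\mathrm T}),$$
with $H^\circ$ independent of $\xi$.

Let $G^\circ$ and $u^\circ$ be defined as $G_A(z_{j+m})$ and $u_A(z_{j+m})$, but with $H^\circ$ in place of $H$. Put
$$e=\frac{u_{j+m}-u_j}{\|u_j\|},\qquad e^\circ=\frac{u^\circ-u_j}{\|u_j\|},\qquad p=\sigma G^\circ\xi,\qquad r=\sigma G^\circ v.$$
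Here $p$ is the first-order rotation of the block state, and $\|r\|\le\sigma/\eta\le1/(4a)$. Since $u_j$ vanishes on $S$, the equation for $u_{j+m}$ gives the exact identity
$$e=e^\circ-(\alpha+v\cdot e)\,p-(\xi\cdot e)\,r.\tag{4.7}$$

*Averaging over $\xi$.* Fix $H^\circ$, and put
$$T=\operatorname{tr}\chi_SG^\circ,\qquad\Theta=\mathbb E_\xi\|p\|^2=\frac{\sigma^2}\eta\operatorname{Im}T,\qquad\tau=\sigma|T|,\qquad Q^2=\|e^\circ\|^2+\Theta.$$
The Gaussian vector $e^\circ-\alpha p$ has mean square norm at least $Q^2/2$. The fourth moment of its norm is at most three times the square of the second. By the Paley–Zygmund inequality, $\|e^\circ-\alpha p\|\ge Q/2$ with probability at least $\frac1{12}$.

Also $\mathbb E_\xi|\xi\cdot p|^2\le\tau^2+2\Theta$. By Chebyshev's inequality, each of the following bounds fails with probability at most $\frac1{100}$:
$$\|p\|\le10\sqrt\Theta,\qquad|\xi\cdot e^\circ|\le10Q,\qquad|\xi\cdot r|\le\tfrac12,\qquad|\xi\cdot p|\le10\tau+15Q.$$
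So all five bounds hold together with probability at least $\frac1{25}$.

Suppose that they hold and that $\|e\|\le1$. Multiplying (4.7) by $\xi$ gives
$$|\xi\cdot e|\le2|\xi\cdot e^\circ|+4|\xi\cdot p|\le80Q+40\tau.$$
Inserting this in (4.7), we find
$$\frac Q2\le\|e\|(1+10\sqrt\Theta)+\frac{20Q+10\tau}a.$$
Since $a\ge80$, this implies
$$\|e\|\ge\frac1{11}\Big(\frac{\sqrt\Theta}4-\frac{10\tau}a\Big)_+\qquad\text{when }\Theta\le1.$$
Using $(x-y)_+^2\ge x^2/2-y^2$, we conclude that
$$\mathbb E_\xi X_j\ge c\Big(\Theta-\Theta^2-\frac{3200\,\tau^2}{a^2}\Big),\tag{4.8}$$
with $c$ absolute. For $\Theta>1$ this holds trivially, because the right side is negative.

*Moments of $T$.* Average first over the $\zeta_x$ with $x\in A\setminus K_j$. By (2.6) and the Schur complement formula, for $y\in S$ this replaces $G^\circ_{yy}$ by
$$\frac1{U_y-E-i(1+\eta)-\Sigma_y}.$$
By (2.5), $\operatorname{Im}\Sigma_y\ge0$ and
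$$|\Sigma_y|\le\sum_{x\notin K_j,\ x\ne y}(H^\circ_{xy})^2+\eta^{-1}\sum_{x\in K_j}(H^\circ_{xy})^2.$$
The right side has mean at most $4b^2+2b/a\le\frac14$. So with probability at least $\frac12$ we have both $|\Sigma_y|\le1$ and $|U_y|\le C$. It follows that
$$\mathbb E\operatorname{Im}T\ge c_*R,$$
where $c_*>0$ depends only on $J$ and the law of $U_0$.

In the other direction, (2.5) and (2.6) show that the average of $T$ over the $\zeta_x$, $x\in S$, has modulus at most $R$. Lemma 2.2 and the bound $0\le\operatorname{Im}G^\circ\le1/\eta$ give
$$\mathbb E(\operatorname{Im}T)^2\le R^2+\mathbb E\operatorname{tr}(\chi_S\operatorname{Im}G^\circ\chi_S)^2\le R^2+R/\eta\le2R/\eta,$$
where we used $R\eta=ab\le1$. Since $|T|^2=\operatorname{Re}T^2+2(\operatorname{Im}T)^2$, the second identity in (2.6) gives $\mathbb E|T|^2\le5R/\eta$.

Put $\theta=\sigma^2R/\eta=b/(64a)$. We have shown that
$$\mathbb E\Theta\ge c_*\theta,\qquad\mathbb E\Theta^2\le\theta/a^2,\qquad\mathbb E\tau^2\le5\theta.$$
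Choose $a$ so that $16001/a^2\le c_*/2$, and take the expectation of (4.8). ∎

### 4.4 Conclusion of Proof

**Proposition 4.3.** *For $E\in J$ and $\eta\ge0$,*
$$\mathbb E\,Y(E+i\eta)^{-1}\le C_1\max(\eta,1/L)^{D_-}.\tag{4.9}$$

*Proof.* Let $n$ be the largest multiple of $m$ with $2^n\le L$ and $\eta_n\ge\eta$. If there is no such $n\ge0$, the bound follows from $Y\ge1$. Otherwise $2^n\ge C_1^{-1}\min(L,1/\eta)$, and $Y(E+i\eta)\ge\|w_n\|^2$.

Let $j\in\{0,m,\dots,n-m\}$, and suppose that $j$ and $j+m$ are good. We claim that
$$\log\frac{\|w_{j+m}\|^2}{\|w_j\|^2}\ge\frac{X_j}3-C\varepsilon^{1/4}.\tag{4.10}$$
This is clear if the ratio is at least $2$. If it is smaller, (4.5) gives
$$\|w_{j+m}-w_j\|\ge\big(X_j^{1/2}-24\varepsilon^{1/8}\big)\|w_j\|.$$
By (2.2), the ratio is then at least $1+X_j/2-C\varepsilon^{1/4}$. The claim follows because $\log(1+x)\ge x\log2$ on $[0,1]$.

For all other $j$, the left side of (4.10) is nonnegative. Each scale that is not good affects at most two values of $j$. Therefore
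$$\log\|w_n\|^2\ge\frac13\sum_jX_j-B_n-Cb^2n.$$

Since $X_j$ is $\mathcal F_{j+m}$-measurable, Proposition 4.2 gives
$$\mathbb E\exp\Big(-\frac1{720}\sum_jX_j\Big)\le e^{-cbn/m}.$$
Using $\|w_n\|\ge1$, the Cauchy–Schwarz inequality and Proposition 4.1, we obtain
$$\mathbb E\|w_n\|^{-2}\le\mathbb E\big(\|w_n\|^2\big)^{-1/480}\le\exp\big(-cbn/m+Cb^2(n+1)\big).$$
For small $b$ we have $b^2\ll b/m$, and (4.9) follows. ∎

*Proof of (1.3) and (1.4).* In (3.3), take $s=1-1/\log(1/b)$, so that $\nu=eC_0\,b\log(1/b)$. Let $\eta\downarrow0$. By monotone convergence,
$$\mathbb E\,Y(E)^{s/2}\le C_1L^{sD_+/2},\qquad D_+=2\nu/s.\tag{4.11}$$

For the upper bounds, use $\rho\le1/\pi$ in (2.8). Then apply Jensen's inequality, with (4.9) when $1<q\le2$ and with (4.11) when $\frac23\le q<1$.

For the lower bounds, Markov's inequality shows that each of the events
$$Y(E)\le C_1L^{D_+},\qquad Y(E)\ge C_1^{-1}L^{D_-}$$
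has probability at least $\frac34$. Intersect the appropriate one with the event in Proposition 2.3, and use (2.8).

All estimates are uniform in the position of the origin in $\Lambda$. Averaging over that position gives the bounds on $I_q(L)$. ∎

### 4.5 Infinite Volume Limit

*Proof of Theorem 1.2.* Now let $K_k=(-2^k,2^k)\cap\mathbb Z$. By (3.3) with $s=\frac12$ and by (3.5) with $j=0$,
$$\mathbb E\|u_{K_k}\|^{1/2}\le C_12^{k/100},\qquad\mathbb E\|u_{K_k}\|_k^{1/2}\le C_12^{k/50}.$$
Then (3.4) gives
$$\mathbb E\|u_{K_{k+1}}-u_{K_k}\|^{1/2}\le C_1\eta^{-1/4}2^{-k/5}.$$
So for each $z$, the vector $u_{K_k}(z)$ converges almost surely in $\ell^2$ to a limit $u(z)$. Taking $2^k\approx\eta^{-2}$, we see that
$$\mathbb E\|u(z)\|^{1/2}\le C_1\eta^{-1/50},\qquad 0<\eta\le1.$$

The Stieltjes transform of $\mu_k$ is $(V_0-z+h\cdot u_{K_k})^{-1}$. Almost surely it converges on a countable dense set of $z$. The second moments of the $\mu_k$ are bounded by $V_0^2+\|h\|^2$, so $\mu_k$ converges weakly to a probability measure $\mu$.

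With $Y=\|u(z)\|^2$,
$$\operatorname{Im}F(z)=\frac{\eta Y}{(V_0-\gamma)^2+\eta^2Y^2},$$
where $\gamma$ is real, and $\gamma$ and $Y$ are independent of $V_0$. Integrating over $V_0$ gives
$$\mathbb E(\operatorname{Im}F)^{1/4}\le C\,\mathbb E(\eta Y)^{1/4}\le C_1\eta^{1/4-1/50},\qquad\eta\,\mathbb E(\operatorname{Im}F)^2\le\tfrac12\,\mathbb E\,Y^{-1}.$$
By Fatou's lemma and the first bound, almost surely $\operatorname{Im}F(E+i0)=0$ for almost every $E$. So $\mu$ is singular.

The second bound and (4.9) give (1.6). An atom in the interior of $J$ would keep $\eta\int_J(\operatorname{Im}F)^2dE$ bounded away from zero as $\eta\downarrow0$. By Fatou's lemma, there is almost surely no such atom. ∎

## 5 Level Statistics

It remains to prove (1.5). The moments with small $q$ are determined by the small components of the eigenvectors, and a crude bound on level spacings is enough to control these.

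Let $(\lambda_k,\varphi_k)$ be the eigenpairs of the minor on $\Lambda\setminus\{0\}$, and put $r_k=(h\cdot\varphi_k)^2$. Consider the event $\Omega$ on which:

- the $\lambda_k$ within distance $1$ of $J$ are separated by at least $L^{-3}$;
- $r_k\ge L^{-6}$ for all $k$;
- $\|h\|\le L$ and $|V_0|\le L$.

By Lemma 2.2, the first condition fails with probability at most $C/L$. Given the minor, $h\cdot\varphi_k$ is Gaussian with variance at least $b^2/(4L^2)$. So the second condition fails with probability at most $C_1/L$. Hence $P(\Omega)\to1$ as $L\to\infty$, uniformly in the position of the origin.

On $\Omega$, let $E_\alpha\in J$, and let $\lambda_k$ be the nearest eigenvalue of the minor. Every other $\lambda_l$ is at distance at least $L^{-3}/2$ from $E_\alpha$. The eigenvalue equation is
$$V_0-E_\alpha=\sum_l\frac{r_l}{\lambda_l-E_\alpha}.$$
For large $L$ it gives $r_k/|\lambda_k-E_\alpha|\le4L^5$. Therefore
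$$|\psi_\alpha(0)|^{-2}=1+\sum_l\frac{r_l}{(\lambda_l-E_\alpha)^2}\le1+4L^8+\frac{16L^{10}}{r_k}\le CL^{16}.$$

Proposition 2.3 with $q=1$, summed over sites, shows that the expected number of eigenvalues in $J$ is at least $cL$. This remains true after restriction to $\Omega$, because the number of eigenvalues never exceeds $L$. Thus
$$\mathbb E\sum_{E_\alpha\in J}|\psi_\alpha(0)|^{2q}\ge C_1^{-1}L^{1-16q}.$$
Averaging over the position of the origin proves (1.5) and completes the proof of Theorem 1.1. ∎
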